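\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fL}{\mathfrak{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\begin{document}

\title[The modular isomorphism problem]{On the modular isomorphism problem for groups with commutator subgroup of exponent $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modular isomorphism problem asks whether a finite $p$-group can be recovered from its group algebra over $\Fp$. For $p=2$ it cannot, and the first counterexamples have a commutator subgroup of order $4$. For odd $p$ the problem is open.

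We show that for $p\ge5$ every finite $p$-group whose commutator subgroup has exponent dividing $p^2$ is determined by its group algebra. There is no restriction on the class, the derived length or the number of generators. In fact the exponent condition is needed only for the centralizer of one elementary abelian normal subgroup. It follows that, for $p\ge5$, all finite groups of exponent dividing $p^3$ and all groups of order dividing $p^8$ are determined. The proof combines a conjugacy theorem for gradings with a count of homomorphisms by Gauss sums.
\end{abstract}


\maketitle

\parskip=8pt plus 2pt minus 2pt

\section{Introduction}

\subsection{Motivation}

The modular isomorphism problem asks: if $G$ and $H$ are finite $p$-groups with $\Fp G\simeq\Fp H$, must $G$ and $H$ be isomorphic? The question appears in Brauer's survey \cite{Brauer}, and its history is told in \cite{Margolis}. Over the $p$-adic integers the answer is yes, because any two normalized group bases are conjugate \cite{RS}. Over $\Fp$ even a cyclic group usually has many non-conjugate group bases. An isomorphism of groups therefore cannot simply be read off from an isomorphism of algebras.

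Progress has come one family at a time. The answer is positive for abelian groups \cite{Deskins}, for metacyclic groups \cite{Baginski,SandlingMeta}, for groups of order at most $p^5$ \cite{Passman,SalimSandling}, and for groups whose commutator subgroup is central of exponent $p$ \cite{Sandling}. Very recently Tuzzolo \cite{Tuzzolo} treated groups of odd order with a short Jennings series. These include the groups of exponent $p$ and class less than $p$. They also include the groups of class at most $p-2$ and exponent dividing $p^2$ whose commutator subgroup has exponent $p$.

Commutators of order $p^2$ are a real obstacle. Garc\'ia-Lucas, Margolis and del R\'io \cite{GMR} found non-isomorphic $2$-groups with isomorphic modular group algebras, and the commutator subgroup of their groups is cyclic of order $4$ and not central. It is natural to ask whether a non-central commutator of order $p^2$ can have the same effect when $p$ is odd. Groups with cyclic commutator subgroup were examined from this point of view in \cite{GRS,GR}. There the problem is solved for two-generated groups of odd order whose commutator subgroup is cyclic of order at most $p^3$. The proofs use a classification of those groups, and no such classification is available in general.

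The purpose of this paper is to settle the problem for all groups with commutator subgroup of exponent dividing $p^2$, provided $p\ge5$.

\subsection{Statement of the main theorem}

We write $X'$ for the commutator subgroup of a group $X$.

\begin{theorem}\label{th:main}
Let $p\ge5$ be prime and let $G$ be a finite $p$-group. Suppose that $G$ has an elementary abelian normal subgroup $E$ such that $C_G(E)'$ has exponent dividing $p^2$. If $H$ is a group with $\Fp H\simeq\Fp G$, then $H\simeq G$.

In particular, this holds whenever $G'$ has exponent dividing $p^2$.
\end{theorem}

The last sentence is the case $E=1$. Note that the quotient $G/C_G(E)$ is unrestricted. For example, take
\[
N=\langle x,y : x^{p^3}=y^{p^3}=1,\ x^{-1}yx=y^{1+p}\rangle,
\]
which has a non-central commutator subgroup of order $p^2$. The theorem applies to the regular wreath product of $N$ with any finite $p$-group.

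In Corollary \ref{co:small} we deduce that, for $p\ge 5$, finite groups of exponent dividing $p^3$ and groups of order dividing $p^8$ are determined by their group algebras over $\Fp$. We do not settle the problem for arbitrary groups of odd order, and we make no claim for $p=3$.

\subsection{Outline of paper}

A normal subgroup $N$ of $G$ grades the group algebra by $G/N$. Our plan is to match gradings of this kind for $G$ and $H$, making $N$ smaller until it has class at most two, and then to count homomorphisms into $G$ and $H$.

Section \ref{se:derivations} provides the tools for comparing gradings. Section \ref{se:pcentral} describes the groups in which a non-central commutator of order $p^2$ gets in the way. Section \ref{se:classtwo} contains the counting argument. We prove Theorem \ref{th:main} in section \ref{se:proof}, where Lemmas \ref{le:obstruction}--\ref{le:extend} deal with the non-central commutators. Section \ref{se:small} gives the applications, and the final section discusses the hypotheses.

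\section{Derivations and gradings}\label{se:derivations}

Until the final section $p\ge5$. We let $k$ be a finite field whose degree over $\Fp$ is a power of $p$, and we will sometimes enlarge $k$ to another such field. Its ring of Witt vectors is $W$. The letter $J$ denotes the radical of the algebra under discussion. A \emph{group basis} of $kN$ is a subgroup of $1+J$ which is a $k$-basis. We write ${}^gx=gxg^{-1}$ and $[a,b]=a^{-1}b^{-1}ab$.

For a normal subgroup $A$, we let $I(A)$ be the ideal generated by the elements $a-1$, $a \in A$, in the ambient group ring. When an elementary abelian normal subgroup $E$ of $G$ has been fixed, we put $I=I(E)$ and $\Gamma=kG/I^2$. The group $G$ embeds in $\Gamma$. If $E\le N\trianglelefteq G$, then $\Gamma$ is graded by $G/N$, with identity component $\Gamma_N=kN/I^2$.

Our first result shows that certain gradings are conjugate. The use of exponentials to move a torus goes back to Winter \cite{Winter}; see \cite{AM} for the version for gradings.

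\begin{definition*}
Let $R$ be a finite-dimensional local algebra with $R/J=k$, and fix an ideal $\fj\subset J$. A derivation $F$ of $R$ is \emph{small} if $F(R)\subset\fj+J^2$ and $F(\fj)\subset J^2$. It is \emph{cubic} if there is an ideal $\fs$ with $F(R)\subset\fs$, $F(\fs)\subset\fs^2$ and $\fs^3=0$.
\end{definition*}

Small derivations are nilpotent, and they form a Lie algebra containing the inner derivations. If $F$ is cubic, then $F^i(a)F^j(b)=0$ for $i+j\ge3$. Hence $\exp F=1+F+F^2/2$ is an automorphism. Since $p\ge5$, every operator $X$ satisfies
\begin{equation}\label{eq:Ad}
(\exp F)X(\exp F)^{-1}=\sum_{i=0}^4\frac{(\ad F)^iX}{i!}.
\end{equation}

\begin{lemma}\label{le:conjugacy}
Let $\fL$ be a Lie algebra of derivations of $R$ containing the inner derivations. Let $D_1,\dots,D_r$ and $D_1',\dots,D_r'$ be two commuting families in $\fL$, diagonalizable over $k$, such that $D_i^p=D_i$ and $D_i'-D_i$ is small.

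Suppose that each weight space of $(\ad D_i)_i$ on $\fL$ of nonzero weight is spanned by inner derivations and by members of a set $\mathcal F$ of small cubic weight vectors.

Then, after enlarging $k$, there is an automorphism $\psi$ with $\psi D_i'\psi^{-1}=D_i$ for all $i$. It is a product of inner automorphisms and automorphisms $\exp(\lambda F)$ with $\lambda\in k$ and $F\in\mathcal F$.
\end{lemma}

\begin{proof}
Conjugation by any of the listed automorphisms changes $D_i'$ by a small element of $\fL$, and so preserves the hypotheses. Assume that $D_i'=D_i$ for $i<j$, and put $D=D_j$ and $D'=D_j'$. Let $R_0$ be the common kernel of the $D_i$ with $i<j$, and let $\mathfrak M$ be their centralizer in $\fL$. We will use only units of $R_0$ and elements of $\mathcal F\cap\mathfrak M$, so these $D_i$ are not disturbed.

We first make $D'-D$ inner. Put $\fn_0=\mathfrak M/\ad R_0$. The nonzero eigenspaces of $\ad D$ generate a subalgebra $\fn_1$ of $\fn_0$, and it is an ideal. Put $\fn_{i+1}=[\fn_1,\fn_i]$. Since $\fn_1$ is represented by small derivations, Engel's theorem gives $\fn_i=0$ for large $i$.

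By \eqref{eq:Ad}, taking commutators and products of exponentials, we find for each $F\in\fn_i$, $i\ge1$, an automorphism which acts on $\fn_0$ as $1+\ad F$ plus an operator raising the filtration by more than $i$.

In $\fn_0$ write $D'=D+X_0+X_1$, where $X_0$ commutes with $D$ and $X_1$ lies in the sum of the nonzero eigenspaces. Suppose that $X_1\in\fn_i$. On $\fn_i/\fn_{i+1}$ the operator $\ad X_0$ equals $\ad(D'-D)$, so it is nilpotent. Therefore $\ad D'$ is invertible on the nonzero eigenspaces of $\ad D$ there. Choose $F\in\fn_i$ with $[D',F]\equiv X_1 \bmod \fn_{i+1}$. Conjugating by the automorphism attached to $F$ puts $X_1$ in $\fn_{i+1}$.

We may thus assume that $[D,D']$ is inner. The inner derivations form a restricted ideal in the algebra of all derivations. Hence, for every power $q$ of $|k|$, we have $(D'-D)^q\equiv D'^q-D^q=D'-D$ modulo inner derivations. Since $D'-D$ is nilpotent, it is inner.

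Write $D'(x)=D(x)+ax-xa$ with $a\in R_0$, and put $S(x)=D(x)+ax$. Then
\[
S(ux)=S(u)x+uD(x),\qquad S(xu)=D'(x)u+xS(u).
\]
By the first identity, $S^p-S$ is left multiplication by an element of $R$. The eigenvalues of $S$ are therefore roots of one Artin--Schreier polynomial, and we enlarge $k$ to contain them. Some generalized eigenvector $u\in R_0$ of $S$ is a unit; let $\alpha$ be its eigenvalue. Both $u\ker(D-\lambda)$ and $\ker(D'-\lambda)u$ lie in the generalized eigenspace of $\alpha+\lambda$. Summing dimensions over $\lambda$ shows that they are equal. Hence $x\mapsto u^{-1}xu$ carries $D'$ to $D$.
\end{proof}

Now let $N$ be a finite $p$-group, and let $N_H$ be a second group basis of $kN$. Inversion in $N$ and in $N_H$ defines two anti-automorphisms $*$ and $*_H$ of $kN$, which we call their \emph{involutions}. We extend each $\chi\in\Hom(N,\Fp)$ linearly to $kN$. Its restriction to $N_H$ is then a homomorphism into $k$, and we obtain two derivations
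\[
D_\chi(g)=\chi(g)g\quad(g\in N),\qquad D'_\chi(h)=\chi(h)h\quad(h\in N_H).
\]

\begin{lemma}\label{le:involution}\
\begin{enumerate}
\item Some power of the automorphism $\theta={*}\circ{*_H}$ carries $N_H$ to a group basis whose involution is $*$.
\item If $*={*_H}$, then $(D_\chi'-D_\chi)(kN)\subset J^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both involutions act as $-1$ on $J/J^2$. Hence $\theta$ has $p$-power order and has a square root in $\langle\theta\rangle$. As $*_H$ inverts $\theta$, we get $\theta^{1/2}{*_H}\theta^{-1/2}=\theta{*_H}=*$.

For (2), both derivations give $\chi$ when followed by the augmentation. Their difference therefore induces a map on $J/J^2$. It anticommutes with $*$, so this map is zero.
\end{proof}

A derivation $F$ of $kN$ corresponds to the cocycle $c(g)=F(g)g^{-1}$ for the conjugation action, and inner derivations correspond to coboundaries. The part of a cocycle supported on a union of conjugacy classes is again a cocycle. If $c$ is supported where $\chi=i$, then $[D_\chi,F]=iF$. Shapiro's lemma gives
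\[
H^1(N,k[g^N])\simeq\Hom(C_N(g),k),
\]
by restricting to $C_N(g)$ and taking the coefficient of $g$.

\begin{lemma}\label{le:classes}
Let $g,x\in N$ be such that $q=[g,x]$ is central of order $p$. Assume that $x\in Z_2(N)$ or that $N$ has class at most $3$.
\begin{enumerate}
\item For every cocycle $c$ and every $h\in C_N(g)$, the coefficients of $c(h)$ on $g\langle q\rangle$ sum to zero.
\item Let $\eta\in\Hom(C_N(g),k)$ satisfy $\eta(x^p)=0$. Then the corresponding class in $H^1(N,k[g^N])$ is represented by a cubic derivation with values in $(q-1)^2kN$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $x$ normalizes $C_N(g)$, and $C_N(g)$ has index $p$ in $S=C_N(g)\langle x\rangle$. Let $c$ be a cocycle of $S$ with values in $k[g\langle q\rangle]$, corresponding to $\eta$. For $h\in C_N(g)$, the coefficient of $x^igx^{-i}$ in $c(h)$ is
\[
\eta(x^{-i}hx^i)=\eta(h)+i\,\eta([h,x])+\tbinom i2\eta([[h,x],x]).
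\]
This has degree at most $2$ in $i$. So $(q-1)^3$ annihilates $c(h)$, and $c(h)$ is a multiple of $(q-1)^{p-3}$. This gives (1).

If $\eta(x^p)=0$, then $(q-1)^{p-1}c(x)=c(x^p)=0$. After subtracting a coboundary we have $c(x)=0$, and then all values of $c$ lie in $\fs=(q-1)^{p-3}kN$. Corestriction from $S$ to $N$ represents the class of $\eta$ by a derivation $F$ with values in $\fs$. The element $F(q)q^{-1}$ is a multiple of the class sum of $g$, hence of $(q-1)^{p-1}$. Since $2p-5\ge p$ and $3(p-3)\ge p$, we obtain $F(\fs)\subset\fs^2$ and $\fs^3=0$.
\end{proof}

The last lemma of this section passes from a grading on $\Gamma_N$ to a grading on $\Gamma$. Its proof is modelled on Coleman's lemma \cite{Coleman}.

\begin{lemma}\label{le:refine}
Let $E\le M<N$ be normal subgroups of a finite $p$-group $G$, with $E$ elementary abelian and $|N:M|=p$. Let $H\to G/N$ be a surjection with kernel $N_H$, and let $\varphi:kH\to\Gamma$ be a surjective $G/N$-graded homomorphism. Assume that
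\begin{enumerate}
\item $\varphi(a)$ is $G/M$-homogeneous for all $a\in N_H$, and
\item for each $g\in N\setminus M$ there is $x\in C_N(E)$ with $1\ne[g,x]\in E$.
\end{enumerate}
Then $H\to G/N$ lifts to a surjection $H\to G/M$, and there is a surjective $G/M$-graded homomorphism $\varphi_1:kH\to\Gamma$. It satisfies $\varphi_1(h)=\varphi(h)$ whenever $h\in H$ and $\varphi(h)$ is $G/M$-homogeneous.
\end{lemma}

\begin{proof}
We claim that a central element of $\Gamma_N$ supported outside $M$ lies in $I$. Let $gf$, with $f\in kE/I^2$, be its part on a coset $gE$. With $x$ as in (2) we have $([g,x]-1)f=0$, and so $f\in I$.

Let $h\in H$, and write $\varphi(h)=\sum h_i$ as a sum of $G/M$-homogeneous components, with $h_0$ a unit. For $a\in N_H$, the elements $\varphi(a)$ and $\varphi({}^ha)$ have the same degree, because $N/M$ is central in $G/M$. Hence $h_i\varphi(a)=\varphi({}^ha)h_i$ for each $i$, and $h_ih_0^{-1}$ is central in $\Gamma_N$. By the claim, $h_i\in I$ for $i\ne0$.

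Since $I^2=0$ in $\Gamma$, the rule $\varphi_1(h)=h_0$ is multiplicative, and the degree of $h_0$ defines the lift $H\to G/M$. Finally, $\varphi_1$ is $G/N$-graded and agrees with $\varphi$ on $kN_H$, so it is surjective.
\end{proof}

\section{$p$-central groups}\label{se:pcentral}

A $p$-group is \emph{$p$-central} if its elements of order $p$ are central. We use two standard facts, valid for odd $p$.
\begin{itemize}
\item If $E$ is maximal among the elementary abelian normal subgroups of a finite $p$-group $G$, then every element of order $p$ in $C_G(E)$ lies in $E$ \cite{Alperin}.
\item If $N$ is $p$-central, then so is $N/\Omega_1(N)$ \cite{Buckley}. Hence $\Omega_i(N)$ has exponent dividing $p^i$, and $[\Omega_{i+1}(N),N]\le\Omega_i(N)$.
\end{itemize}

Throughout this section $N$ is $p$-central, $E=\Omega_1(N)$, and $N'$ has exponent dividing $p^2$. Then $[N',N]\le E$. So $N$ has class at most $3$ and is regular, and $N'$ is abelian. Moreover $[a,b]^p=[a^p,b]=[a,b^p]$, and this expression is multiplicative in $a$ and in $b$.

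For $g\in N$ put $T_g=\{x\in N:[g,x]\in E\}$. The map $x\mapsto[g,x]$ is a homomorphism on $T_g$ with kernel $C_N(g)$. We call its image $Y_g$. It contains $[g,N']$ and all the elements $[g,x]^p$, and it is trivial only when $g$ is central.

\begin{definition*}
An element $g\in N$ is \emph{thin} if $|Y_g|\le p$.
\end{definition*}

\begin{lemma}\label{le:thick}
If $g$ is not thin, then $H^1(N,k[g^N])$ is spanned by classes of cubic derivations with values in $I^2$.
\end{lemma}

\begin{proof}
Let $\eta\in\Hom(C_N(g),\Fp)$. We have $(xx')^p=x^px'^p[x',x]^{\binom p2}$ and $T_g'\le C_N(g)$. Hence $x\mapsto\eta(x^p)$ is a homomorphism $T_g/C_N(g)\to\Fp$. Its domain has order at least $p^2$, so it has a nontrivial kernel. Now apply Lemma \ref{le:classes}(2).
\end{proof}

For a subgroup $Y\le E$ of order $p$, let $N_Y$ be generated by the elements $g$ with $Y_g=Y$. We call $Y$ \emph{exceptional} if $N_Y$ has class $3$. We also set $C=C_N(N')$.

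\begin{lemma}\label{le:structure}
Suppose that $N$ is generated by thin elements.
\begin{enumerate}
\item If $Y\ne\tilde Y$, then $[N_Y,N_{\tilde Y}]=1$.
\item For each exceptional $Y$ there are $y\in C$, $z\in N'$ and a nonzero $\mu_Y\in\Hom(N,\Fp)$ such that $Y=\langle z^p\rangle$, the element $y^pz^{-1}$ is central, and
\[
[z,g]=z^{p\mu_Y(g)},\qquad [y,g]\in z^{\mu_Y(g)}E\qquad(g\in N).
\]
\item We have $C=\bigcap_Y\ker\mu_Y$ and $C'\le Z(N)$. If $a^p\in N'$, then $\mu_Y(a)=0$ for all $Y$.
\item The set of thin elements outside $C$ is the disjoint union, over the exceptional $Y$, of the sets
\[
X_Y=\{g\notin C:Y_g=Y\}=\{g:Y_g=Y,\ \mu_Y(g)\ne0\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1). If $Y_a\cap Y_b=1$, then $[a,b]^p=1$. So $[a,b]\in E$, and therefore $[a,b]\in Y_a\cap Y_b=1$. Thus $N$ is a central product of $Z(N)$ and the groups $N_Y$.

(2). The $p$th powers in $N_Y'$ lie in $Y$. Since $N_Y'$ is not central, it contains an element $z$ of order $p^2$, and $N_Y'\le\langle z\rangle E$. Define $\mu=\mu_Y$ by the first displayed formula; it is nonzero. For $a,b\in N_Y$ write $[a,b]\in z^{\beta(a,b)}E$. Then $\beta$ is an alternating $\Fp$-valued form, and the Jacobi identity reads
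\[
\beta(a,b)\mu(g)+\beta(b,g)\mu(a)+\beta(g,a)\mu(b)=0.
\]
Choose $a,b$ with $\beta(a,b)=1$, and put $y=a^{\mu(b)}b^{-\mu(a)}$. Then $\beta(y,g)=\mu(g)$ on $N_Y$. By (1), the second formula holds on all of $N$. It gives $[y^p,g]=[z,g]$, so $y^pz^{-1}$ is central. Also $\mu(y)=\beta(y,y)=0$, so $y\in C$ by (1).

(3). The group $N'$ is generated by central elements and the elements $z$. This describes $C$, and the Jacobi identity gives $[C',N]=1$. If $a^p\in N'$, then $z^{p\mu_Y(a)}=[y,a^p]=1$.

(4). If $\mu_Y(g)\ne0$, then $Y\le Y_g$.
\end{proof}

We will also need to locate two central subgroups inside the group algebra. For this we use the $p$-adic logarithm as in \cite{Oliver}.

\begin{lemma}\label{le:centre}
The non-central class sums of $N$ lie in $I^2$. Let $N_H$ be any group basis of $kN$, and put
\[
E_H=\Omega_1(Z(N_H)),\qquad K=N'\cap Z(N),\qquad K_H=N_H'\cap Z(N_H).
\]
Then $I(E_H)=I$, and $K_H$ and $K$ have the same image in $kN/I^2$.
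\end{lemma}

\begin{proof}
A non-central class $g^N$ is stable under multiplication by $Y_g$. So its sum $\kappa\in WN$ is a multiple of the sum of a central subgroup of order $p$. Hence $\kappa$ reduces into $I^{p-1}$, and
\begin{equation}\label{eq:classsum}
\kappa^i\in p^{i-1}Z(WN)\qquad(i\ge1).
\end{equation}

Put $Z=Z(N)$. The non-central class sums span the ideal $\fc=Z(kN)\cap[kN,kN]$ of $Z(kN)$, and $Z(kN)=kZ\oplus\fc$ (see \cite{SandlingSurvey}). The same holds for $N_H$. Reduction modulo $\fc$ therefore gives an isomorphism $\pi:kZ(N_H)\to kZ$.

The map $\pi$ matches the ideals of elements with $p$th power zero, and these are generated by $E_H-1$ and $E-1$. Hence $|E_H|=|E|$ and $I(E_H)\subset I$, so the two ideals are equal. Since $I(N_H')=I(N')\supset\fc$, the map $\pi$ also matches the ideals generated by $K_H-1$ and $K-1$. It remains to prove that $\pi(h)\in Z$ for $h\in K_H$.

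Lift $h$ to $f(1+b)$, where $f\in WZ$ has augmentation $1$ and $b$ is a $W$-combination of non-central class sums. Let $\tau$ be the projection of $W[1/p]N$ onto $W[1/p]Z$. It is a trace, so $\tau\circ\log$ is a homomorphism on the units of $WN$ which are congruent to $1$ modulo the radical \cite[Chapter 2]{Oliver}. Our lift differs from a product of commutators by an element of $1+pWN$. Thus
\[
\log f+\tau\log(1+b)\in pWZ.
\]

We claim that $\tau(b^i/i)\in pWZ$ for all $i$. In $b^i/i$, the coefficient of a monomial $\kappa_1^{i_1}\cdots\kappa_l^{i_l}$ in distinct class sums lies in $i_j^{-1}W$ for each $j$. If some $i_j\ge2$, then \eqref{eq:classsum} shows that the term is divisible by $p$. Otherwise we use the fact that $\fc$ is an ideal. This proves the claim.

Hence $\log f\in pWZ$. The element $f\exp(-\log f)$ is then a lift of $\pi(h)$ with logarithm $0$, so it is a torsion unit of augmentation $1$. Such units of $WZ$ lie in $Z$ \cite[Theorem 7.3]{Oliver}.
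\end{proof}

\section{Extensions of groups of class two}\label{se:classtwo}

The goal of this section is the following result.

\begin{proposition}\label{pr:classtwo}
Let $G$ and $H$ be finite $p$-groups with surjections onto $Q$, whose kernels are $C$ and $C_H$. Let $E,K\le Z(C)$ be normal in $G$, with $E$ elementary abelian and
\[
C'\le K,\qquad K^{p^2}=1,\qquad\Omega_1(K)\le E.
\]
Let $E_H$ and $K_H$ satisfy the same conditions in $H$. Suppose that there is a $Q$-graded isomorphism
\[
\varphi:kH/I(E_H)^2\to kG/I(E)^2
\]
which maps $I(E_H)$ onto $I(E)$ and $K_H$ onto $K$. Then $G\simeq H$.
\end{proposition}

We assume these hypotheses for the balance of the section. Comparing dimensions gives $|E|=|E_H|$ and $|C|=|C_H|$. We identify $K_H$ with $K$ and write it additively. The two actions of $Q$ on $K$ agree, since $K$ is central in $\Gamma_C$. The $Q$-modules $A=C/K$ and $B=C_H/K$ carry $K$-valued commutator forms $\omega_A$ and $\omega_B$. Reducing the identity components modulo $I(K)$ and passing to $J/J^2$, we obtain from $\varphi$ an isomorphism $w:B\otimes k\to A\otimes k$.

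We begin with a retraction from units onto group elements. It plays the role that Whitcomb's retraction \cite{Whitcomb} plays over the integers. For a finite abelian $p$-group $X$, let $d:WX\to WX\otimes X$ be the derivation $x\mapsto x\otimes x$. For $S\le X$, let $t_S:WX\otimes X\to W\otimes X$ sum the coefficients, in the first factor, over $S$.

\begin{lemma}\label{le:rho}
For $u\in1+J\subset kX$, choose a lift $\tilde u\in WX$ and put
\[
\rho_X(u)=t_{\Omega_1(X)}(\tilde u^{-1}d\tilde u).
\]
Then $\rho_X$ is a well-defined homomorphism which commutes with automorphisms of $X$. It is the identity on $X$, and it is trivial on $1+I(\Omega_1(X))^2$. If $p^jX=0$ and $u=\sum u_xx$, then
\[
p^{j-1}\rho_X(u)=\sum u_x^{p^{j-1}}\otimes p^{j-1}x.
\]
\end{lemma}

\begin{proof}
Two lifts differ by a factor $\exp(pf)$. It contributes $p\,t_{\Omega_1(X)}(df)=0$. The derivation $d$ maps $I(\Omega_1(X))^2$ into $I(\Omega_1(X))\otimes X$, which is killed by $t_{\Omega_1(X)}$. For the last formula, note that $u^{p^{j-1}}$ is supported on $\Omega_1(X)$, where $t_{\Omega_1(X)}$ is the augmentation. The other assertions are clear.
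\end{proof}

To apply the lemma we need an abelian group, and we find one by taking two copies of $\Gamma_C$. The group $P=G\times_QH\times_QG\times_QH$ acts on $\Gamma_C\otimes_k\Gamma_C$ by
\[
(g_1,h_1,g_2,h_2)(v_1\otimes v_2)=g_1v_1\varphi(h_1)^{-1}\otimes g_2v_2\varphi(h_2)^{-1}.
\]
For $m\in\{1,2\}$, let $P_m$ be the quotient of $P$ by the kernel of
\[
K^4\to K,\qquad(z_1,z_1',z_2,z_2')\mapsto m^2(z_1-z_1')-(z_2-z_2').
\]
It is an extension of $\bar P=P/K^4$ by $K$. Let $\fa\trianglelefteq P_m$ be the preimage of
\[
\bar\fa=\{(a,b,ma,-mb):a\in A,\ b\in B\}\simeq A\oplus B.
\]
The commutator form on $A\oplus B\oplus A\oplus B$ is the orthogonal sum of $m^2\omega_A$, $-m^2\omega_B$, $-\omega_A$ and $\omega_B$. It vanishes on $\bar\fa$, so $\fa$ is abelian. Let $E_\fa\le\Omega_1(\fa)$ be generated by $\Omega_1(K)$ and the images of the elements $(e,e',e^m,e'^{-m})$ with $e\in E$ and $e'\in E_H$.

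\begin{lemma}\label{le:split}
There is a crossed homomorphism $\nu\mapsto u_\nu$ from $P_m$ to the units of augmentation $1$ in $k\fa/I(E_\fa)^2$, with $u_\nu=\nu$ for $\nu\in\fa$. Consequently there is a crossed homomorphism $r:P_m\to\fa$ which is the identity on $\fa$.
\end{lemma}

\begin{proof}
Let $L=(C\times C)/\{(z,m^2z):z\in K\}$, and let $E_L$ be the image of $E\times E$ in $L$. Then $V=kL/I(E_L)^2$ is a quotient of $\Gamma_C\otimes\Gamma_C$ on which $P_m$ acts.

The algebra $V/I(K)V$ is commutative, and its $J/J^2$ is $(A\oplus A)\otimes k$. An element $(a,b)\in\bar\fa$ acts on it as multiplication by a unit with linear part
\begin{equation}\label{eq:linear}
(a-wb,\ ma+m\,wb).
\end{equation}
These linear parts span $J/J^2$, so the units generate the algebra. By Nakayama's Lemma, $1$ generates $V$ over $k\fa$.

The ideal $I(E_\fa)^2$ annihilates $V$. Moreover $|\fa|=|L|$ and $|E_\fa|=|E|^2/|\Omega_1(K)|=|E_L|$. Comparing dimensions, we see that $V$ is free of rank one over $k\fa/I(E_\fa)^2$. Define $u_\nu$ by $\nu\cdot1=u_\nu\cdot1$. To obtain $r$, apply $\rho_\fa$ and then a $\Z_p$-linear map $W\to\Z_p$ fixing $1$.
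\end{proof}

\begin{lemma}\label{le:adjoint}
For each $j\ge2$ there are $WQ$-linear maps
\[
s:(B/p^jB)\otimes W\to(A/p^jA)\otimes W,\qquad s':(A/p^jA)\otimes W\to(B/p^jB)\otimes W
\]
such that $\omega_A(a,sb)=\omega_B(s'a,b)$, and such that $ss'$ and $s's$ are the identity on multiples of $p^{j-1}$. Moreover $w$ restricts to a $Q$-equivariant isometry
\[
\frac{\Omega_1(B)+pB}{pB}\otimes k\ \longrightarrow\ \frac{\Omega_1(A)+pA}{pA}\otimes k,
\]
where the forms are evaluated on representatives killed by $p$.
\end{lemma}

\begin{proof}
Take $m=1$, and for now allow any $j\ge1$. Put $X=\bar\fa/p^j\bar\fa$, and let $r_j(\nu)$ be the value of $\rho_X$ on the image of $u_\nu$. The kernel of $P_1\to Q$ acts trivially on $X$. Hence $r_j$ induces a $Q$-equivariant homomorphism on $A\oplus B\oplus A\oplus B$.

Put $\nu_a=(a,0,-a,0)$ and $\nu_b=(0,b,0,b)$. Let $-sb$ be the $A$-component of $r_j(\nu_b)$, let $-s'a$ be the $B$-component of $r_j(\nu_a)$, and extend $W$-linearly. By \eqref{eq:linear}, the linear parts of $u_{\nu_b}$ and $u_{\nu_a}$ in $\bar\fa\otimes k$ are $(-wb,0)$ and $(0,-w^{-1}a)$. Lemma \ref{le:rho} now shows that, on multiples of $p^{j-1}$, the maps $s$ and $s'$ are induced by the $(j-1)$st Frobenius twists of $w$ and $w^{-1}$. In particular they are mutually inverse there.

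Next we prove that $\omega_A(a,sb)=\omega_B(s'a,b)$ for $a\in A$ and $b\in B$. When $j=1$ we assume that $pa=0$ and $pb=0$. Choose lifts $\nu,\nu'\in P_1$ of $\nu_a,\nu_b$; they commute. Let $u,u'\in W\fa$ lift $u_\nu,u_{\nu'}$. The cocycle identity gives
\[
{}^{\nu}u'/u'=({}^{\nu'}u/u)\,(1+e)\exp(pf),\qquad e\in I(E_\fa)^2,\quad f\in W\fa.
\]
Let $S\le\fa$ be the preimage of $\Omega_1(X)$. For $x\in S$, the commutators $[\nu,x]$ and $[\nu',x]$ are killed by $p$. For $j\ge2$ this holds because $p^2K=0$, and for $j=1$ it holds by our assumption. Hence $\nu$ and $\nu'$ fix $S/E_\fa$ pointwise.

Take logarithms in $W[1/p][\fa/E_\fa]$. We find that the image of $f$ has zero coefficients on $S/E_\fa$. So $t_S(df)\in W\otimes E_\fa$, and $p\,t_S(df)=0$. Now apply $v\mapsto t_S(v^{-1}dv)$ to the displayed identity. The last two factors contribute nothing, and we obtain
\[
[\nu_a,r_j(\nu_b)]=[\nu_b,r_j(\nu_a)].
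\]
The two sides are $-2\omega_A(a,sb)$ and $-2\omega_B(s'a,b)$, as desired.

Finally, $(\Omega_1(B)+pB)/pB$ is the kernel of $p:B/pB\to pB/p^2B$, and similarly for $A$. The case $j=2$ shows that the first Frobenius twist of $w$ matches these two kernels after tensoring with $k$. They are defined over $\Fp$, so $w$ matches them too. For $j=1$ we have $s=w$ and $s'=w^{-1}$, and the last assertion follows.
\end{proof}

The maps $s$ and $s'$ need not be invertible. Even so, they let us compare Gauss sums. Fix a finitely generated $\Z Q$-module $U$ and a complex character $\xi$ of the group of biadditive maps $U\times U\to K$. For a finite $\Z_pQ$-module $X$ with a $K$-valued form $\omega$, set
\[
\gamma(X)=\sum_{f\in\Hom_Q(U,X)}\xi(f^*\omega).
\]
This is the Gauss sum of a homogeneous quadratic function on a group of odd order. It is therefore a positive real number times a fourth root of unity. It is multiplicative on orthogonal sums. For $W$-bilinear forms with values in $K\otimes W$, we define $\gamma$ by composing with the trace $W\to\Z_p$.

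\begin{lemma}\label{le:gauss}
We have $\gamma(A)=\gamma(B)$.
\end{lemma}

\begin{proof}
For a module $X$ with a form, put $X^{(j)}=X/p^jX$ for $j\ge2$ and $X^{(1)}=(\Omega_1(X)+pX)/pX$. These inherit forms as in Lemma \ref{le:adjoint}, and $(X^{(j)})^{(j-1)}=X^{(j-1)}$.

Let $j\ge2$, and put $X=A^{(j)}\otimes W$ and $Y=B^{(j)}\otimes W$. Take the Fitting decompositions $X=X_1\oplus X_0$ and $Y=Y_1\oplus Y_0$ for $ss'-1$ and $s's-1$, where the index $1$ marks the part on which the operator is nilpotent. The decompositions are orthogonal, since the operators are self-adjoint. The map $s(s's)^{-1/2}$ is an isometry $Y_1\to X_1$. The modules $X_0$ and $Y_0$ are killed by $p^{j-1}$, so they are unchanged by the operation $(j-1)$. Therefore
\[
\frac{\gamma(X)}{\gamma(Y)}=\frac{\gamma(X_0)}{\gamma(Y_0)}=\frac{\gamma(X^{(j-1)})}{\gamma(Y^{(j-1)})}.
\]
At level $1$ the ratio is $1$, by Lemma \ref{le:adjoint}. Hence $\gamma(A\otimes W)=\gamma(B\otimes W)$.

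The degree $n=[k:\Fp]$ is odd, so the trace form of $W$ has square discriminant and has an orthonormal basis. Thus $\gamma(A)^n=\gamma(B)^n$. Again because $n$ is odd, we conclude that $\gamma(A)=\gamma(B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:classtwo}]
By a theorem of Lov\'asz \cite{Lovasz}, it suffices to show that $|\Hom(T,G)|=|\Hom(T,H)|$ for every finite group $T$. We fix a homomorphism $T\to Q$ and count its lifts.

The set $\mathcal F_G$ of lifts to $G/K$ is empty or is a torsor under $Z^1(T,A)$. Each $f\in\mathcal F_G$ has an obstruction $o(f)\in H^2(T,K)$ to lifting it to $G$. If $o(f)=0$, then it has $|Z^1(T,K)|$ lifts. By Fourier inversion it is enough to prove, for each character $\xi$ of $H^2(T,K)$, that
\[
\Sigma_G=\sum_{f\in\mathcal F_G}\xi(o(f))
\]
is equal to the corresponding sum $\Sigma_H$.

Following Baer \cite{Baer}, write the group law of $C$ as $ab=a+b+\frac12[a,b]$ for an abelian group structure $+$. Multiplying lifts then gives
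\[
o(f+x)=o(f)+\delta_f(x)+\tfrac12\,x\cup x\qquad(x\in Z^1(T,A)).
\]
Here $\delta_f$ is the connecting map of $0\to K\to(C,+)\to A\to0$, with $T$ acting through $f$. The cup product is taken with $\omega_A$, and it is symmetric.

Call $f$ \emph{critical} if $\xi\circ\delta_f$ is trivial. If there is no critical $f$, then either $\mathcal F_G$ is empty or $\xi\circ\delta_f$ is nontrivial on the radical of $\xi(x\cup x')$. In both cases $\Sigma_G=0$. If $f$ is critical, then
\[
\Sigma_G=\xi(o(f))\sum_x\xi(\tfrac12\,x\cup x).
\]
Let $U$ be the augmentation ideal of $\Z T$ tensored over $\Z T$ with $\Z Q$. Then $Z^1(T,A)=\Hom_Q(U,A)$, and the cochain $x\cup x$ is a linear function of $x^*\omega_A$. Extend $\xi$ to a character of all $2$-cochains. The last sum is then of the form $\gamma(A)$, and by Lemma \ref{le:gauss} it is the same for $B$. So it remains to compare critical points and their values.

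Let $\bar r:\bar P\to\bar\fa$ be induced by the map $r$ of Lemma \ref{le:split}. If we subtract the cocycle $\bar r\circ\Phi$ from a lift $\Phi:T\to\bar P$, the result lands in the image of $\ker r$. This kernel is a complement to $\fa$, so the result lifts to $P_m$. Its four components therefore satisfy
\begin{equation}\label{eq:vanish}
m^2\bigl(o(f_1)-o(f_1')\bigr)-\bigl(o(f_2)-o(f_2')\bigr)=0.
\end{equation}

Suppose that $f'\in\mathcal F_H$ is critical, and take $m=1$. For $\sigma\in T$ there is a unique $f(\sigma)\in G/K$, lying over the image of $\sigma$, such that $\bar r(f(\sigma),f'(\sigma),f(\sigma),f'(\sigma))$ has zero $A$-component. This defines an element $f\in\mathcal F_G$. Applying our construction to $\Phi=(f+x,f',f-x,f')$ gives
\[
(f+y+x,\ f'+y',\ f+y-x,\ f'-y'),
\]
where $y$ depends additively on $x$. By \eqref{eq:vanish} we have $\xi(\delta_f(x)+x\cup y)=1$. Replacing $x$ by $-x$ and dividing, we get $\xi(\delta_f(x))=1$. Thus $f$ is critical. By symmetry, $\mathcal F_G$ has a critical point if and only if $\mathcal F_H$ does.

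Finally, let $f$ and $f'$ be critical, and take $m=2$. From $\Phi=(f,f',f,f')$ we obtain $(f+x,f'+x',f+2x,f'-2x')$. The quadratic terms in \eqref{eq:vanish} cancel, leaving $\xi(o(f)-o(f'))^3=1$. Since $p\ne3$, the critical values agree, and $\Sigma_G=\Sigma_H$.
\end{proof}

\section{Recovering $G$ from its group algebra}\label{se:proof}

We now assume the hypotheses of Theorem \ref{th:main}. Enlarging $E$ shrinks $C_G(E)$, so we take $E$ maximal among the elementary abelian normal subgroups of $G$. Section \ref{se:pcentral} then applies to every $N$ with $E\le N\le C_G(E)$.

Our strategy is as follows. We first descend to a normal subgroup $N$ generated by thin elements. In this stage we keep an exact isomorphism for $N$, but we work modulo $I^2$ for $G$. The exact isomorphism is then used once, in Lemmas \ref{le:obstruction} and \ref{le:almost}, to show that the next gradings nearly agree. Lemma \ref{le:extend} removes the remaining discrepancy. On a first reading one may go from Lemma \ref{le:descend} directly to the proof of the theorem.

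\begin{definition*}
A normal subgroup $N\ge E$ of $G$ is \emph{matched} if, for some $k$, there exist
\begin{itemize}
\item a surjection $H\to G/N$, with kernel $N_H$,
\item an isomorphism $\iota:kN_H\to kN$ which respects the involutions, and
\item a $G/N$-graded homomorphism $\varphi:kH\to\Gamma$ which agrees on $kN_H$ with $\iota$ modulo $I^2$.
\end{itemize}
\end{definition*}

In this situation $\varphi$ is surjective, and we use $\iota$ to regard $N_H$ as a group basis of $kN$.

\begin{lemma}\label{le:descend}
There is a matched subgroup $N\le C_G(E)$ which is generated by its thin elements.
\end{lemma}

\begin{proof}
By Lemma \ref{le:involution}(1), $G$ is matched. Let $N$ be a minimal matched subgroup, and suppose that it does not have the required properties. We choose $M\trianglelefteq G$ with $E\le M<N$ and $|N:M|=p$, as follows.

Case 1: $N\not\le C_G(E)$. Put $E_0=E\cap Z(N)$, and pick $e\in E\setminus E_0$ which is central in $G/E_0$. Then $C_N(e)$ is a proper subgroup of $N$, and it is normal in $G$. Take $M\ge C_N(e)$. For $g\in N\setminus M$, Lemma \ref{le:classes}(2) applies with $x=e$ and any $\eta$.

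Case 2: $N\le C_G(E)$. Take $M$ containing all thin elements. For $g\in N\setminus M$, Lemma \ref{le:thick} applies.

In both cases, for $g\in N\setminus M$ the space $H^1(N,k[g^N])$ is spanned by cubic derivations with values in $I^2$. In both cases condition (2) of Lemma \ref{le:refine} holds.

Let $\chi\in\Hom(N,\Fp)$ have kernel $M$. Apply Lemma \ref{le:conjugacy} to $D_\chi$ and $D_\chi'$, taking $R=kN$, $\fj=0$, and all derivations for $\fL$. Their difference is small by Lemma \ref{le:involution}(2). We obtain $\psi$ such that $\psi(N_H)$ consists of $N/M$-homogeneous elements. This $\psi$ lies in the group $\mathcal N$ of automorphisms which are congruent to an inner automorphism modulo $I^2$.

The involution of $\psi(N_H)$ is $\psi{*}\psi^{-1}$. The automorphism ${*}\psi{*}\psi^{-1}$ lies in $\mathcal N$ and preserves the $N/M$-grading. By Lemma \ref{le:involution}(1) we may therefore assume that $\psi$ commutes with $*$.

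Replace $\iota$ by $\psi\iota$, and conjugate $\varphi$ by a unit which induces $\psi$ modulo $I^2$. Lemma \ref{le:refine} gives a surjection $H\to G/M$ and a $G/M$-graded homomorphism which is unchanged on $kN_H$. The map $\iota$ restricts to an isomorphism $kM_H\to kM$. So $M$ is matched, a contradiction.
\end{proof}

We fix such an $N$, and use the notation of Lemmas \ref{le:structure} and \ref{le:centre}. The gradings of $kN$ by $N/C$ are not covered by the argument just given, since the sets $X_Y$ consist of thin elements. What controls them is an obstruction to extending a derivation to order $p$. Obstructions of this kind were studied by Gerstenhaber \cite{Gerstenhaber}.

\begin{lemma}\label{le:obstruction}
Let $\psi=1+tF+\cdots$ be a $k[t]$-algebra automorphism of $kN[t]/(t^{p+1})$. Then $F(N')\subset I$.
\end{lemma}

\begin{proof}
Let $c$ be the cocycle of $F$. For $g\in N$, let $c_g(h)$ be the sum of the coefficients of $c(h)$ on $gE$. Then $c_g$ is a homomorphism on $T_g\ge N'$, and we must show that it vanishes on $N'$.

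If $g$ is central, then $T_g=N$ and we are done. Otherwise $c_g$ vanishes on $C_N(g)$, by Lemma \ref{le:classes}(1). This settles the case $g\in C$. If $g$ is not thin, then $c_g$ vanishes on $T_g$, by Lemma \ref{le:thick}.

We are left with $g\in X_Y$. Take $y$ and $z$ as in Lemma \ref{le:structure}, and let $v=y^pz^{-1}\in Z(N)$. Then $T_g=C_N(g)\langle z\rangle$. Moreover $c_g(z)=c_g(y^p)$, and this is the sum of the coefficients of $c(y)$ on $g\langle z\rangle E$.

The conjugacy class of $g^p$ is $g^pY$. Let $\ell$ be the sum of the coefficients on this class; it is a trace. By regularity, $a^p\in g^pY$ if and only if $a\in g\langle z\rangle E$. The $p$th power map is additive modulo $[kN,kN]$, so
\[
\ell(c(y)^p)=c_g(z)^p.
\]

For $a\in N$, lift $\psi(a)a^{-1}$ to $u_a\in1+tWN[t]/(t^{p+1})$. Let $\Theta(a)\in p^{-1}W/pW$ be the coefficient of $t^p$ in $\ell(\log u_a)$. The map $\ell\circ\log$ is additive and is invariant under conjugation. Hence $\Theta$ is independent of the lifts and is a homomorphism on $N$. Since $z\in N'$, we have $p\Theta(y)=\Theta(v)$. Only the $p$th term of the logarithm has a denominator divisible by $p$, so $p\Theta(y)=\ell(c(y)^p)$ in $W/pW$.

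It remains to show that $\Theta(v)=0$. As $\psi(v)$ is central, we may choose $u_v=1+tb+\cdots$ with coefficients in $Z(WN)$. By \eqref{eq:classsum}, $b^p\in W[Z(N)]+pZ(WN)$. Now $\ell$ vanishes on $W[Z(N)]$, and it maps $Z(WN)$ into $pW$. Hence $\Theta(v)=0$, as desired.
\end{proof}

Let $V_Y\subset\Gamma_N$ be the span of $X_Y$, and put $V=\bigoplus_YV_Y$. Conjugation by $G$ permutes the summands. Let $\mathcal Z$ be the space of cocycles $N\to I\cap V$ which vanish on $Z(N)$. We identify each of them with the corresponding derivation $F$ of $\Gamma_N$. Such an $F$ has values in $I$ and kills $I$. Hence $1+F$ is an automorphism, and $(1+F)(1+F')=1+F+F'$.

\begin{lemma}\label{le:almost}
After enlarging $k$ and conjugating $\varphi$ by a unit of $\Gamma_N$, there is $F\in\mathcal Z$ such that $(1+F)\varphi(a)$ is $N/C$-homogeneous for all $a\in N_H$.
\end{lemma}

\begin{proof}
Let $\fL$ be the set of derivations of $kN$ which map $EN'$ into $I$. It is a Lie algebra. It contains the inner derivations, and it contains $D_\chi$ for each $\chi\in\Hom(N/C,\Fp)$.

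We claim that $D_\chi'\in\fL$. Since $\chi$ kills $I=I(E_H)$, the derivation $D_\chi'$ kills $E_H$ and so preserves $I$. Now suppose that $a\in N_H$ and $a^p\in N_H'$. The image of $a-1$ in $k[N/N']$ has $p$th power zero, so it lies in $I(\Omega_1(N/N'))$. By Lemma \ref{le:structure}(3), $\chi(a)=0$. It follows that $\chi|_{N_H}$ is a $k$-combination of reductions of homomorphisms $\chi_i:N_H\to\Z/p^2\Z$, say with coefficients $\lambda_i$. The automorphism
\[
h\mapsto h\prod_i(1+\lambda_it)^{\chi_i(h)}\qquad(h\in N_H)
\]
of $kN[t]/(t^{p+1})$ has linear term $D_\chi'$. Lemma \ref{le:obstruction} now proves the claim.

A weight vector in $\fL$ of nonzero weight has a cocycle supported outside $C$. We split the cocycle according to the $N$-orbits of cosets of $E$, and each piece $c$ again belongs to $\fL$. If $c$ is supported on elements which are not thin, then it is inner modulo $I^2$, by Lemma \ref{le:thick}.

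Otherwise $c$ is supported on the orbit of a coset $gE$ with $g\in X_Y$. By Shapiro's lemma, the class of $c$ modulo $I$ is determined by the homomorphism $c_g$ on $T_g=C_N(g)\langle z\rangle$. This vanishes on $C_N(g)$ by Lemma \ref{le:classes}(1), and on $z$ because $c\in\fL$. So, after subtracting a coboundary, $c$ has values in $I$. Its values on $Z(N)$ are combinations of non-central class sums, and hence lie in $I^2$. Thus $c$ induces an element of $\mathcal Z$.

We may now apply Lemma \ref{le:conjugacy} to $R=\Gamma_N$, $\fj=I$ and the image of $\fL$, letting $\chi$ run through a basis of $\Hom(N/C,\Fp)$. The differences $D'_\chi-D_\chi$ are small by Lemma \ref{le:involution}(2). The inner automorphisms form a normal subgroup, so the resulting $\psi$ is an inner automorphism followed by $1+F$ for some $F\in\mathcal Z$.
\end{proof}

\begin{lemma}\label{le:extend}
Let $C\le L\le N$ with $L\trianglelefteq G$. Let $c:G\to V\cap\Gamma_L$ be a cocycle whose restriction to $N$ is an element $F\in\mathcal Z$. Then $1+F$ extends to a $G/L$-graded automorphism of $\Gamma$.
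\end{lemma}

\begin{proof}
Let $c_Y(g)$ be the component of $c(g)$ in $V_Y$. Let $F_Y\in\mathcal Z$ be the restriction of $c_Y$ to $N$. Put
\[
u_Y(g)=1+c_Y(g)+\tfrac12\bigl(c_Y(g)^2+F_Y(c_Y(g))\bigr).
\]

Modulo $I$ the cocycle $c$ vanishes on $N$, so its values are fixed by $N$. On each coset of $\langle z\rangle E/E$ in $X_Y/E$, the element $y$ acts as multiplication by a generator of $\langle z\rangle E/E$. Therefore
\[
c_Y(g)\in\fs:=I+(z-1)^{p-1}\Gamma_N.
\]
Now $z$ is central modulo $I$, and $(z-1)^p\in I$, and $F_Y(\fs)\subset(z-1)^{p-2}I$. It follows that
\[
\fs^3=\fs\,F_Y(\fs)=F_Y(\fs)\,\fs=0.
\]

Let $g,g'\in G$ and $\tilde Y=g^{-1}Yg$. Put $a=c_Y(g)$ and $b={}^gc_{\tilde Y}(g')$, so that $c_Y(gg')=a+b$. The cocycle identity for $c$ gives
\[
{}^g(F_{\tilde Y}(v))=F_Y({}^gv)-a\cdot{}^gv+{}^gv\cdot a\qquad(v\in\Gamma_N).
\]
We calculate
\begin{align*}
u_Y(g)\cdot{}^gu_{\tilde Y}(g')&=1+a+b+ab+\tfrac12\bigl(a^2+b^2+F_Y(a+b)-ab+ba\bigr)\\
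&=u_Y(gg').
\end{align*}

The element $u_Y(g)$ lies in the span of $N_Y$. By Lemma \ref{le:structure}(1), factors belonging to different $Y$ commute. Hence $g\mapsto\bigl(\prod_Yu_Y(g)\bigr)g$ is a homomorphism. On $N$ it agrees with $1+F$, and in particular it fixes $E$. It therefore induces a $G/L$-graded endomorphism of $\Gamma$. This is bijective on $\Gamma_N$, and hence on $\Gamma$.
\end{proof}

We now assemble these results.

\begin{proof}[Proof of Theorem \ref{th:main}]
We descend a chain of normal subgroups $L$ of $G$ from $N$ to $C$, with successive indices $p$. For each $L$ we construct a lift $H\to G/L$ of the given surjection, together with a surjective $G/L$-graded homomorphism $\varphi:kH\to\Gamma$, such that
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $\ker\varphi=I(E_H)^2$, $\varphi(I(E_H))=I$ and $\varphi(K_H)=K$;
\item there is $F\in\mathcal Z$, with cocycle supported on $L$, such that $(1+F)\varphi(a)$ is $N/C$-homogeneous for all $a\in N_H$.
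\end{enumerate}
For $L=N$ this is provided by Lemmas \ref{le:centre} and \ref{le:almost}.

Suppose that it has been done for $L$, and let $M<L$ be the next term. Since $N/M$ is elementary abelian, we may choose $\chi\in\Hom(N/M,\Fp)$ which is nonzero on $L$. Extend it to a function on $G$ by $\chi(ag_i)=\chi(a)$, where $a\in N$ and the $g_i$ are coset representatives, one of which is $1$. Since $L/M$ is central in $G/M$, the number $\chi(gg')-\chi(g)-\chi(g')$ depends only on $gL$ and $g'L$.

Extend $\chi$ linearly to $\Gamma$; it kills $I$. Define linear operators on $\Gamma$ by
\[
D(g)=\chi(g)g\quad(g\in G),\qquad D'(\varphi(h))=\chi(\varphi(h))\varphi(h)\quad(h\in H).
\]
The second is well defined by (a). On $G/L$-homogeneous elements $D$ and $D'$ fail the Leibniz rule by the same amount. So $D'-D$ is a derivation, and its cocycle on $G$ has values in $\Gamma_L$. By (b), its restriction to $\Gamma_N$ is
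\[
(1-F)D(1+F)-D=[D,F]=\sum_{i\in\Fp}iF_i,
\]
where $F_i\in\mathcal Z$ is the part of $F$ whose cocycle is supported where $\chi=i$.

The set of $g\in L\cap\bigcup_YX_Y$ with $\chi(g)=i$ is a union of cosets of $E$, and it is stable under conjugation by $G$. Let $c_i$ be the part of the cocycle of $D'-D$ supported on this set. Then $\sum_{i\ne0}c_i/i$ is a cocycle on $G$ which restricts to $F-F_0$. By Lemma \ref{le:extend}, $1+F-F_0$ extends to a $G/L$-graded automorphism $\psi$ of $\Gamma$.

For $a\in N_H$, the element $(1+F_0)\psi\varphi(a)$ is $N/C$-homogeneous. Since $F_0$ preserves the $N/M$-grading, $\psi\varphi(a)$ is $N/M$-homogeneous. Each $g\in L\setminus M$ has $\mu_Y(g)\ne0$ for some $Y$, and the corresponding $z\in C$ satisfies $1\ne[g,z]\in E$. Hence Lemma \ref{le:refine} applies to $M<L$ and $\psi\varphi$. It produces a $G/M$-graded homomorphism which agrees with $(1+F-F_0)\varphi$ on $kN_H$. The automorphism $1+F-F_0$ fixes $I$ and $K$ pointwise, so (a) still holds. Condition (b) holds with $F_0$. This completes the induction.

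At $L=C$ we apply Proposition \ref{pr:classtwo} with $Q=G/C$. By Lemma \ref{le:structure}(3) we have $C'\le K$, and the other conditions on $E$ and $K$ are clear. The subgroups $E_H$ and $K_H$ are normal in $H$, and $\Omega_1(K_H)\le E_H$. By (a) their images have trivial degree, so they are central subgroups of the kernel $C_H$ of $H\to Q$. Finally, $C_H/K_H$ embeds in
\[
k[C_H/K_H]/I(E_H)^2\simeq\Gamma_C/I(K),
\]
which is commutative. So $C_H'\le K_H$. The proposition gives $G\simeq H$.
\end{proof}

\section{Groups of small exponent or order}\label{se:small}

Because $C_G(E)$ is $p$-central, the hypothesis of Theorem \ref{th:main} can hold even when $G'$ has large exponent. We record two instances.

\begin{corollary}\label{co:small}
Let $p\ge5$, and let $G$ be a finite group of exponent dividing $p^3$ or of order dividing $p^8$. If $\Fp H\simeq\Fp G$, then $H\simeq G$.
\end{corollary}

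\begin{proof}
Let $E$ be a maximal elementary abelian normal subgroup. Put $N=C_G(E)$ and $\Omega_i=\Omega_i(N)$. If $N/\Omega_2$ is abelian, then Theorem \ref{th:main} applies. This is so when $N=\Omega_3$, which settles the first case.

Now suppose that $|G|\le p^8$ and that $N/\Omega_2$ is not abelian. Since $\Omega_3/\Omega_2$ is central in $N/\Omega_2$, the group $N/\Omega_3$ is not cyclic. Hence $|\Omega_4/\Omega_3|\ge p^2$. Each group $\Omega_{i+1}/\Omega_{i-1}$ has a central commutator subgroup of exponent dividing $p$. So the $p$th power map induces injective homomorphisms $\Omega_{i+1}/\Omega_i\to\Omega_i/\Omega_{i-1}$.

It follows that $G=\Omega_4$ has order $p^8$ and that these maps are bijective for $i\le3$. Thus $|G:G^p|\le p^2$. For odd $p$ this implies that $G$ is metacyclic \cite[III.11.4]{Huppert}, and metacyclic groups are determined by their group algebras over $\Fp$ \cite{Baginski,SandlingMeta}.
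\end{proof}

\section{Necessity of conditions}

Theorem \ref{th:main} has two hypotheses, one on the prime and one on the exponent.

Some condition on the prime is necessary. The groups of \cite{GMR} have commutator subgroup of order $4$, so the theorem is false for $p=2$. We do not know whether it holds for $p=3$. We used $p\ge5$ in \eqref{eq:Ad}, in Lemma \ref{le:classes}, in the regularity of groups of class $3$, and in the comparison of critical values.

We have no reason to believe that the condition on the exponent is necessary, but our proof depends on it in two ways. In Lemma \ref{le:adjoint}, it makes the commutator form well defined on $A/p^2A$. In sections \ref{se:pcentral} and \ref{se:proof}, it bounds the class of $N$ and gives the relation $y^p\equiv z$ modulo the centre. That relation is what places the discrepancy between the two gradings inside $I$, whose square we may discard. For larger exponents one meets relations $y^{p^s}\equiv z$ with $s\ge2$, and our argument gives no such conclusion for them.

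\end{document}
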